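\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption H}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\loc}[1]{[\![#1]\!]}
\newcommand{\Gt}{\widetilde G}
\newcommand{\Res}{\mathcal G_\xi}
\newcommand{\cmax}{\overline\chi}
\newcommand{\cmin}{\underline\chi}

\title{Luck's Criterion for Percolation\\ on High-Dimensional Quasicrystals}
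\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bond percolation on a non-periodic point set in $\R^d$, with a bond between any two points at distance at most $L$. Luck's criterion predicts that for $d>6$ the lack of periodicity does not change the critical exponents, provided that the geometry on scale $R$ fluctuates by much less than $R^{-2}$. We prove this for almost periodic point sets. Suppose that the translations which preserve all but a fraction $R^{-s}$ of the points come within distance $O(R)$ of every vector, for some $s>2$. Then for large $L$ the triangle condition holds, there is no infinite cluster at criticality, and $\gamma=\beta=1$, $\delta=2$, $\nu=1/2$, $\eta=0$. This covers almost every cut-and-project set of codimension less than $d/2$. For every $s<2$ the conclusion can fail. The proof combines an operator form of the lace expansion with a ground state transform and elliptic regularity.
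\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Critical percolation in high dimensions}

Above six dimensions, critical percolation is expected to resemble a critical branching process. For spread-out models on $\Z^d$ this is well understood:
\begin{itemize}
\item Hara and Slade \cite{HS90} verified the triangle condition, which gives the exponents $\gamma=\beta=1$ and $\delta=2$ \cite{AN84,BA91};
\item the exponents $\nu=1/2$ and $\eta=0$ were obtained in \cite{Har90} and \cite{HHS03}.
\end{itemize}
Other routes to the mean-field regime have been found recently \cite{DP24,DMPS26,BR26}, and the absence of an infinite critical cluster has been announced for all quasi-transitive graphs with $p_c<1$ \cite{OAI26}. Dickson and Heydenreich \cite{DH22} allow the vertices to carry independent random marks, and handle them by writing the lace expansion as an equation between operators. In each of these works the law of the model has a large group of symmetries. This leaves the following question.
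\begin{center}
\emph{Do the mean-field exponents persist on a graph that has long-range order but no period?}
\end{center}

\subsection{Aperiodic order}

Harris \cite{Har74} argued that disorder is irrelevant at a critical point if its average over a correlation volume is small compared with the distance to criticality. Luck \cite{Luc93} extended this argument to quasicrystals. If the geometry on scale $R$ fluctuates by a relative amount $R^{-s}$, then the exponents of the periodic model should survive when $s>1/\nu$ and may change when $s<1/\nu$. In terms of the wandering exponent $\omega$, one has $s=d(1-\omega)$. For percolation above six dimensions the threshold is thus $s=2$. Numerical mean-field computations for layered spin systems show that the exponents can indeed change once this threshold is reached \cite{BB97}.

The rigorous results closest to ours are planar. Gallone and Mastropietro \cite{GM24} proved Harris--Luck irrelevance for the Ising model with weak quasi-periodic couplings. Hof \cite{Hof98} studied percolation on Penrose tilings, and Grimmett and Manolescu \cite{GM14} proved universality for isoradial graphs, which include the rhombic Penrose tilings with their canonical edge weights. We are not aware of a quasicrystal in dimension $d\ge3$ for which a percolation exponent, or the absence of an infinite critical cluster, has been established.

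We obtain five exponents for a large class of quasicrystals in every dimension $d>6$, under a condition with exactly Luck's threshold. The obstacle is that each region has its own local critical point. Taking $L$ large makes these nearly equal, but any fixed error dominates close enough to $p_c$. Control of the errors is therefore needed on all scales.

\subsection{Percolation on a Delone Set}

Let $\Lambda\subset\R^d$ be a \emph{Delone set}: its points are uniformly separated, and every ball of some fixed radius contains one. Join distinct $x,y\in\Lambda$ by a bond if $|x-y|\le L$, and declare bonds open independently with probability $p$. With $\C(x)$ the open cluster of $x$, put
\[
\tau_p(x,y)=\Pp_p(x\leftrightarrow y),\qquad \chi_p(x)=\E_p|\C(x)|,\qquad \theta_p(x)=\Pp_p(|\C(x)|=\infty),
\]
and let $p_c$ be the infimum of those $p$ with $\theta_p\not\equiv0$. We regard $\tau_p$ as a matrix indexed by $\Lambda$. Its powers are matrix powers, and $I$ is the identity matrix. We write $\br x=1+|x|$.

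\subsection{Overview}

The results and examples are in Section~\ref{sec:results}. Section~\ref{sec:prelim} collects standard percolation estimates and a regularity lemma for non-local operators. Section~\ref{sec:exp} gives two expansions, one for $\tau_p$ and one for its increment in $p$.

Our bootstrap includes the ratio $\sup_x\chi_p(x)/\inf_x\chi_p(x)$. As long as this ratio is close to one, conjugation by $\chi_p$ turns $\tau_p^{-1}$ into a small perturbation of a massive Laplacian, and the perturbation is in divergence form (Section~\ref{sec:sub}). This gives pointwise bounds on $\tau_p$. It also shows that the factor by which $\chi_p(x)$ grows while its supremum doubles varies slowly on scales below the correlation length. If $s>2$, this factor is nearly invariant under a set of translations that is dense on such a scale, so it is nearly constant. The errors are summable over successive doublings, which closes the bootstrap (Section~\ref{sec:uniform}). The theorems follow in Section~\ref{sec:proofs}. The examples are verified in Appendix~\ref{app:ex}, and the regularity lemma is proved in Appendix~\ref{app:op}.

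\section{Results}\label{sec:results}

\subsection{Two-Point Function and Critical Exponents}

\begin{assumption}
The set $\Lambda$ is Delone, and there are $s>0$ and $C_0<\infty$ with the following property. For every $R\ge1$, every ball of radius $C_0R$ contains a vector $t$ such that
\begin{equation}\label{eq:H}
\sup_{x\in\R^d}\big|\big(\Lambda\,\triangle\,(\Lambda+t)\big)\cap B(x,R)\big|\le C_0R^{d-s}.
\end{equation}
\end{assumption}

Thus two regions of diameter $R$ can be matched, after a shift of order $R$, up to a fraction $O(R^{-s})$ of their points. Quantitative almost periodicity of a similar kind is used in homogenisation theory \cite{AGK16}. Throughout, the constants $c,C>0$ and those implicit in $\lesssim$ and $\asymp$ depend only on $d$ and $\Lambda$.

\begin{theorem}\label{thm:main}
Let $d>6$ and let Assumption H hold with $s>2$. There is $L_0$ such that for $L\ge L_0$ we have $p_c\asymp L^{-d}$ and, for all $x\in\Lambda$ and $p<p_c$,
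\begin{gather}
\tau_{p_c}(x,y)\asymp L^{-d}\br{(x-y)/L}^{2-d}\qquad(y\in\Lambda\setminus\{x\}),\label{eq:eta}\\
\chi_p(x)\asymp\frac{p_c}{p_c-p},\label{eq:gamma}\\
\sum_y\tau_p(x,y)\exp\Big(c\,\frac{|x-y|}{L}\sqrt{1-p/p_c}\Big)\le C\chi_p(x).\label{eq:exp}
\end{gather}
\end{theorem}

\begin{corollary}\label{cor:exp}
In the setting of Theorem~\ref{thm:main}, the triangle condition holds in the form $\tau_{p_c}^3(x,y)\le I(x,y)+CL^{-d}$. Moreover, for all $x\in\Lambda$,
\begin{align*}
\theta_p(x)&\asymp(p-p_c)/p_c&&(p_c\le p\le2p_c),\\
\Pp_{p_c}(|\C(x)|\ge n)&\asymp n^{-1/2}&&(n\ge1),\\
\chi_p(x)^{-1}\sum_y|x-y|^2\tau_p(x,y)&\asymp L^2p_c/(p_c-p)&&(p_c/2\le p<p_c).
\end{align*}
In particular $\theta_{p_c}\equiv0$, and $\gamma=\beta=1$, $\delta=2$, $\nu=1/2$, $\eta=0$.
\end{corollary}

The number $2$ in the hypothesis cannot be lowered.

\begin{theorem}\label{thm:sharp}
Let $d>6$ and $0<s<2$. There is a set $\Lambda\subset\Z^d$ containing $0$ and satisfying Assumption H with exponent $s$, such that the following holds for all large $L$. As $p$ increases to the critical probability of $\Z^d$ with range $L$, the supremum $\sup_x\chi_p(x)$ diverges while $\chi_p(0)$ stays bounded. In particular \eqref{eq:gamma} fails.
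\end{theorem}

\subsection{Examples of Point Sets}

Let $\mathbb L\subset\R^d\times\R^m$ be a lattice that projects injectively to $\R^d$, and let $\Omega\subset\R^m$ be compact and convex with non-empty interior. The associated \emph{cut-and-project set} of codimension $m$ is
\[
\Lambda=\{x\in\R^d:(x,x^*)\in\mathbb L\text{ for some }x^*\in\Omega\}.
\]

\begin{prop}\label{prop:ex}
Suppose that for some $s,c>0$ every non-zero point $(k,k^*)$ of the dual lattice satisfies $|k|\ge c\br{k^*}^{-1/s}$. Then $\Lambda$ satisfies Assumption H with exponent $s$. This is the case
\begin{itemize}
\item with any $s<d/m$, for almost every lattice $\mathbb L$;
\item with $s=d/m$, if $\mathbb L$ is the Minkowski embedding of the ring of integers of a totally real number field of degree $d+m$.
\end{itemize}
Theorem~\ref{thm:main} therefore applies to these quasicrystals whenever $d>6$ and $m<d/2$.
\end{prop}

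The theorem also covers periodic sets, and Delone sets that differ from a periodic set in $O(R^{d-s})$ points of each ball of radius $R$, for some $s>2$.

\begin{remark}
We prove nothing for $s=2$, or for cut-and-project sets with $m\ge d/2$, such as products of Penrose tilings. Assumption H asks for more than small density fluctuations, so it need not be necessary for a given $\Lambda$. The set in Theorem~\ref{thm:sharp} is a lattice with sparse vacancies, and is not a cut-and-project set.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

Until Theorem~\ref{thm:sharp} is proved we assume $d>6$ and $s>2$. The symbol $o(1)$ refers to $L\to\infty$ and is uniform in $p$ and in the vertices.

\subsection{Rescaling}

Let $Q$ be a cube of side $\ell$ and $y\in\R^d$. Apply Assumption H with $R=\sqrt\ell$ and $t$ near $y$. This gives
\[
|\Lambda\cap(Q+y)|=|\Lambda\cap Q|+O(R\ell^{d-1}+R^{-s}\ell^d).
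\]
All translates of a large cube thus contain asymptotically the same number of points.

From now on we replace $\Lambda$ by $\Lambda/L$, so that bonds have length at most one. Tile $\R^d$ by cubes of side $L^{-1/2}$. Cut each cube into cells $Q_x$ of equal volume, one for each point $x\in\Lambda$ in it. There is then a number $N\asymp L^d$ such that
\begin{equation}\label{eq:cells}
|Q_x|=(1+o(1))v_N,\qquad v_N:=|B(0,1)|/N,
\end{equation}
and every vertex has degree $(1+o(1))N$. Let $J$ be the adjacency matrix, and put
\[
\lambda=pN,\qquad \cmax_p=\sup_x\chi_p(x),\qquad \cmin_p=\inf_x\chi_p(x),\qquad p_*=\sup\{p:\cmax_p<\infty\}.
\]
We often drop the subscript $p$, and a prime indicates a quantity evaluated at $p'$.

Define the matrices $g_a(x,y)=N^{-1}\br{x-y}^{-a}$, $\Gt=g_{d-2}$ and $G=I+\Gt$. Inequalities between matrices are entrywise. A unit ball contains $O(N)$ vertices, so sums can be compared with integrals. For $d>6$ this gives
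\begin{equation}\label{eq:conv}
JG\lesssim N\Gt,\qquad \Gt G\lesssim g_{d-4},\qquad \Gt G^2\lesssim N^{-1},\qquad \|\Gt G(x,\cdot)\|_{\ell^3}\lesssim N^{-2/3},\qquad \kappa G\lesssim G,
\end{equation}
where $\kappa(x,y)=G(x,y)G^2(x,y)$. In particular $G^3\lesssim1$ and $\|G^2(x,\cdot)\|_{\ell^3}\lesssim1$.

\subsection{Probabilistic Lemmas}

For $p'<p$ let $q=(p-p')/(1-p')$. The $p$-configuration is obtained from the $p'$-configuration by opening each closed bond with probability $q$. Cutting an open path at the new bonds and using the BK inequality gives the familiar bound
\begin{equation}\label{eq:series}
\tau\le\sum_{n\ge0}(q\,\tau'J)^n\tau'.
\end{equation}
Hence $\cmax_p$ is continuous on $[0,p_*)$, and it diverges as $p\uparrow p_*$ if $p_*<1$.

For $A\subset\Lambda$, let $\tau^A(v,y)$ be the probability that $v$ and $y$ are joined by an open path with no vertex in $A$. We say that $v$ is connected to $y$ \emph{through} $A$ if $v\leftrightarrow y$ and there is no such path. Let $E(v,y;A)$ be the event that $v$ is connected to $y$ through $A$, and that no pivotal bond $(u,u')$ for $v\leftrightarrow y$ has $v$ connected to $u$ through $A$. Given a directed bond $(u,u')$, let $\widetilde\C$ be the cluster of $v$ after this bond is closed.

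The next lemma is the basic step of the Hara--Slade expansion, together with its BK estimates. It uses no symmetry of the graph; see \cite[Section 2]{HS90}, and \cite[Sections 3 and 4]{BCHSS05} for a presentation on general graphs.

\begin{lemma}\label{lem:HS}
For $p<p_*$,
\begin{gather}
\tau(v,y)-\tau^A(v,y)=\Pp(E(v,y;A))+p\sum_{(u,u')}\E\big[\one_{E(v,u;A)}\tau^{\widetilde\C}(u',y)\big],\label{eq:HS1}\\
\Pp(E(v,y;A))\le\sum_{z\in A}\sum_t\tau(v,t)\tau(t,z)\tau(t,y)\tau(z,y),\label{eq:HS2}\\
\Pp\big(E(v,u;A),\,z'\in\widetilde\C\big)\le\sum_{z\in A}\sum_wD(v,z;w,u)\tau(w,z'),\label{eq:HS3}
\end{gather}
where
\[
D(v,z;w,u)=\sum_t\tau(t,z)\tau(z,u)\big[\tau(v,t)\tau(t,w)\tau(w,u)+\tau(v,w)\tau(w,t)\tau(t,u)\big].
\]
The event $E(x,u;\{x\})$ is that $x$ and $u$ are doubly connected. Its probability is at most $\tau(x,u)^2$, and
\begin{equation}\label{eq:HS4}
\Pp\big(E(x,u;\{x\}),\,x\leftrightarrow z'\big)\le\sum_w\tau(x,w)\tau(x,u)\tau(w,u)\tau(w,z').
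\end{equation}
\end{lemma}

\subsection{A Linear Operator Lemma}

Let $\varphi$ be the uniform probability density on the unit ball. For $\xi\ge1/2$ put
\[
\Res=\sum_{n\ge0}(1+\xi^{-2})^{-n-1}\varphi^{*n},\qquad W_\xi(x)=\br x^{2-d}\br{x/\xi}^{-3}.
\]
Convolution with $\Res$ inverts the operator $F\mapsto(1+\xi^{-2})F-\varphi*F$. Note that $\int W_\xi\lesssim\xi^2$.

\begin{lemma}\label{lem:ell}
Let $d>6$, $\xi\ge1/2$, and let $\eps>0$ be small enough in terms of $d$. Let $b$ be a symmetric Borel function on $\R^d\times\R^d$ and $\mu$ a Borel function on $\R^d$ such that
\begin{equation}\label{eq:contrast}
|\xi^2\mu-1|\le\eps,\qquad|b(x,y)-\varphi(x-y)|\le k(x-y),\qquad k(z):=\eps\br z^{4-2d}+\varphi(0)\one_{\{||z|-1|\le\eps\}}.
\end{equation}
Let $F$ be a bounded Borel function with
\begin{equation}\label{eq:PDE}
\int b(x,y)\big(F(x)-F(y)\big)\dd y+\mu(x)F(x)=h(x)\qquad(x\in\R^d).
\end{equation}
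Then the following hold, with $C$ depending only on $d$.
\begin{enumerate}
\item[(i)] If $|h|\le\xi^{-2}$, then $|F(x)-F(y)|\le C(\br{x-y}/\xi)^{1/2}$.
\item[(ii)] If $|h(x)|\le\br x^{-d-1}$, then $|\Res*h|\le CW_\xi$ and $|F-\Res*h|\le C\eps W_\xi$.
\end{enumerate}
\end{lemma}

\section{The Expansion}\label{sec:exp}

\subsection{Expansion of the two-point function}

For finite $A$ define
\[
\Pi^{A,0}(v,y)=\Pp(E(v,y;A)),\qquad \Pi^{A,n+1}(v,y)=p\sum_{(u,u')}\E\big[\one_{E(v,u;A)}\Pi^{\widetilde\C,n}(u',y)\big].
\]
Write $\tau^{\widetilde\C}=\tau-(\tau-\tau^{\widetilde\C})$ in \eqref{eq:HS1} and iterate. This gives
\begin{equation}\label{eq:lace}
\tau-\tau^A=\Pi^A(I+pJ\tau),\qquad \Pi^A:=\sum_{n\ge0}(-1)^n\Pi^{A,n},
\end{equation}
provided that the series converges and the remainder, which is at most $\Pi^{A,n}pJ\tau$ in absolute value, tends to zero. Both conditions are checked in Section~\ref{sec:diag}. Take $A=\{x\}$ and $v=x$, and define $\Pi$ by $(I+\Pi)(x,y)=\Pi^{\{x\}}(x,y)$. We obtain the Ornstein--Zernike equation
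\begin{equation}\label{eq:OZ}
\tau=(I+\Pi)(I+pJ\tau).
\end{equation}
As in \cite{DH22}, we treat it as an identity between operators.

\subsection{Expansion of the increment}

Let $p'<p<p_*$ and couple the two configurations as above. Let $\C'$ be the $p'$-cluster of $x$, and fix an ordering of the directed bonds. For a bond $(u,v)$ with $u\in\C'$ and $v\notin\C'$, let $A_{uv}$ be the $p$-cluster of $x$ after closing $(u,v)$ and all later bonds that leave $\C'$. If $u,v\in\C'$, put $A_{uv}=\C'$.

A vertex $y$ lies in $\C(x)\setminus\C'$ exactly when some bond $(u,v)$ leaving $\C'$ is open and $v$ is joined to $y$ off $A_{uv}$. Such a bond is unique, because the sets $A_{uv}$ increase along the ordering. Given $\C'$ and $A_{uv}$, the bond $(u,v)$ is open with probability $q$, and the bonds with no endpoint in $A_{uv}$ are independently open with probability $p$. Therefore
\begin{equation}\label{eq:incr}
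\tau(x,y)-\tau'(x,y)=q\sum_{(u,v)}\E\big[\one_{\{u\in\C'\}}\tau^{A_{uv}}(v,y)\big].
\end{equation}
Together with \eqref{eq:lace}, this yields
\begin{equation}\label{eq:incr2}
\tau-\tau'=q\,\tau'J\tau-q\,\Xi(I+pJ\tau),\qquad \Xi(x,y):=\sum_{(u,v)}\E\big[\one_{\{u\in\C'\}}\Pi^{A_{uv}}(v,y)\big].
\end{equation}

\section{Sub-Critical Estimates}\label{sec:sub}

We use two constants $K<\infty$ and $\eps_0\in(0,1/4)$. They depend only on $d$ and are chosen in Section~\ref{sec:gs}. Call $p<p_*$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\lambda\le2,\qquad\tau\le I+2K\Gt,\qquad\cmax\le(1+2\eps_0)\cmin.
\end{equation}
In this section $p$ is admissible and $L$ is large.

\subsection{Diagrammatic bounds}\label{sec:diag}

Define
\begin{align*}
M_0(v,z;y)&=\sum_t\tau(v,t)\tau(t,z)\tau(t,y)\tau(z,y),\\
S_n(w,u;y)&=\sum_{v,z}pJ(u,v)\tau(w,z)M_n(v,z;y),\\
M_{n+1}(v,z;y)&=\sum_{w,u}D(v,z;w,u)S_n(w,u;y).
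\end{align*}
By \eqref{eq:HS2}, \eqref{eq:HS3} and induction, $\Pi^{A,n}(v,y)\le\sum_{z\in A}M_n(v,z;y)$. The following bounds are in the spirit of \cite{HHS03}.

\begin{lemma}\label{lem:diag}
There are numbers $\alpha_n$ with $\sum_n\alpha_n\lesssim1$, and non-negative functions $V_n$, such that
\[
M_n(v,z;y)\le\sum_t\tau(v,t)V_n(t,z;y),\qquad\sup_y\sum_{t,z}V_n(t,z;y)\le\alpha_n.
\]
The identities \eqref{eq:lace} and \eqref{eq:OZ} hold, and $|\Pi|\lesssim N^{-1}(I+g_{2d-4})$.
\end{lemma}

\begin{proof}
Let each of $a_1,\dots,a_j$, $j\le3$, be $G$ or $\Gt$. Put $a=\Gt$ if at least one of them is $\Gt$, and $a=G$ otherwise. Then
\begin{equation}\label{eq:extract}
\prod_{i=1}^ja_i(x_{i-1},x_i)\lesssim a(x_0,x_j)\sum_{l=1}^j\prod_{i\ne l}a_i(x_{i-1},x_i).
\end{equation}
Indeed, a longest step of the line $x_0,\dots,x_j$ contributes at most $C\Gt(x_0,x_j)$ if its length is positive. If all steps have length zero, remove a factor $\Gt$ if there is one.

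Apply \eqref{eq:extract} to the lines $t,w,y$ and $z,u,y$. What remains is a sum of entries of $G^3$. So for $a\in\{G,\Gt\}$,
\begin{equation}\label{eq:rung}
\sum_{w,u}G(t,w)G(z,u)G(w,u)\,a(w,y)\Gt(u,y)\lesssim a(t,y)\Gt(z,y).
\end{equation}
Since $pJ\tau\lesssim\Gt$, the same argument gives $S_0(w,u;y)\lesssim G(w,y)\Gt(u,y)$.

Suppose that $S_n(w,u;y)\le\sigma_n\,a(w,y)\Gt(u,y)$, where $a=G$ for $n=0$ and $a=\Gt$ for $n\ge1$. We bound $S_{n+1}(w_0,u_0;y)/\sigma_n$. By \eqref{eq:rung}, the first term of $D$ contributes at most a constant times
\[
\sum_{t,z}\Gt(u_0,t)\,a(t,y)\,G(t,z)\,G(w_0,z)\Gt(z,y).
\]
By \eqref{eq:extract}, this is at most $C\Gt(u_0,y)\Gt(w_0,y)\sup(aG^2)$. The second term of $D$ contributes at most a constant times
\[
\sum_{w,t,z,u}\big[\Gt(u_0,w)a(w,y)\big]\,G(w,t)G(t,z)G(t,u)\,\big[G(w_0,z)G(z,u)\Gt(u,y)\big].
\]
Apply \eqref{eq:extract} to both brackets to take out $\Gt(u_0,y)\Gt(w_0,y)$. The sum over $w$ leaves at most $(aG)(x_1,t)$ with $x_1\in\{u_0,y\}$. If the step $(z,u)$ was removed, what remains is at most
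\[
\sum_t(aG)(x_1,t)\,G^2(t,w_0)\,G^2(t,y).
\]
In the other two cases it is at most an entry of $aG\kappa G$. By \eqref{eq:conv} and H\"older's inequality, all these remainders are $O(1)$ if $a=G$ and $O(N^{-2/3})$ if $a=\Gt$. We may thus take $\sigma_0,\sigma_1\lesssim1$ and $\sigma_{n+1}=CN^{-2/3}\sigma_n$ for $n\ge1$.

Each term of $M_n$ has exactly one factor containing $v$, and $V_n$ is obtained by deleting it. The sum of $V_0$ is an entry of $\tau^3$. For $V_{n+1}$, the first term of $D$ gives at most $C\sigma_nG^3(y,y)$ by \eqref{eq:rung}, and the second gives at most $C\sigma_n(G^2\kappa G)(y,y)$. This proves the first claim. In particular $M_n\le\alpha_n$, so the series in \eqref{eq:lace} converges and the remainder is $O(|A|\alpha_n\cmax)$.

Finally, $\Pi^{\{x\},0}(x,\cdot)$ equals $1$ at $x$ and is at most $\tau(x,\cdot)^2$ elsewhere. By \eqref{eq:HS4} and \eqref{eq:rung}, $\Pi^{\{x\},n+1}(x,y)\lesssim\sigma_nG(x,y)\Gt(x,y)$. Summing over $n$ gives the bound on $\Pi$.
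\end{proof}

The square of $I+g_{2d-4}$ is bounded by a constant multiple of that matrix. Hence $(I+\Pi)^{-1}=I+\Sigma$ exists, and \eqref{eq:OZ} becomes
\begin{equation}\label{eq:inv}
(I-pJ+\Sigma)\,\tau=I,\qquad|\Sigma|\lesssim N^{-1}(I+g_{2d-4}).
\end{equation}
The operator $\tau$ is bounded and self-adjoint on $\ell^2(\Lambda)$ and has a bounded left inverse. It is therefore invertible, and $\Sigma$ and $\Pi$ are symmetric.

Applying \eqref{eq:inv} to the constant function gives $\chi-pJ\chi+\Sigma\chi=1$. Evaluate this at points where $\chi$ is close to its supremum or its infimum, and use $\cmax\le2\cmin$. We find
\begin{equation}\label{eq:crude}
1-\lambda-o(1)\le1/\cmax\le1/\cmin\le1-\lambda+o(1).
\end{equation}

\begin{lemma}\label{lem:incr}
Let $p'<p$ both be admissible, with $\cmax'\ge\cmax/2$. Then $\chi-\chi'=\tau f$ for a function $f$ with $f\asymp(\lambda-\lambda')\cmax$ everywhere. In particular $(\lambda-\lambda')\cmax\lesssim1$.
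\end{lemma}

\begin{proof}
Since $A_{uv}\subset\C(x)$, the tree-graph inequality gives $\sum_x\Pp(u\in\C',z\in A_{uv})\le\cmax\,\tau^2(z,u)$. By Lemma~\ref{lem:diag} and \eqref{eq:conv},
\[
\sum_x|\Xi(x,y)|\le\cmax\sum_n\sum_{t,z}(\tau^2J\tau)(z,t)\,V_n(t,z;y)\lesssim\cmax.
\]
Substitute $I+pJ\tau=(I+\Sigma)\tau$ in \eqref{eq:incr2}, sum over $x$, and use the symmetry of $\tau$. This gives $\chi-\chi'=\tau f$ with $f=q\,(J\chi'+O(\cmax))$. Now $J\chi'\asymp N\cmax$ and $qN\asymp\lambda-\lambda'$. The last claim follows from $\cmax\ge\tau f\gtrsim(\lambda-\lambda')\cmax^2$.
\end{proof}

\subsection{The Ground State Transform}\label{sec:gs}

Assume $\lambda\ge1/2$, and put $u=\chi/\cmax$ and $\xi=(\lambda\cmax)^{1/2}$. Let $f$ be a bounded function on $\Lambda$ and set $F=(\tau f)/u$. Since $(I-pJ+\Sigma)u=1/\cmax$, equation \eqref{eq:inv} gives
\begin{equation}\label{eq:gs}
\sum_{y\ne x}u(x)u(y)\,(pJ-\Sigma)(x,y)\,\big(F(x)-F(y)\big)+\frac{u(x)}{\cmax}F(x)=u(x)f(x).
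\end{equation}
The only term of order zero is now the mass $u/\cmax$.

Extend $F$ to $\R^d$ so that it is constant on each cell, and multiply \eqref{eq:gs} by $v_N/(\lambda|Q_x|)$. The result is \eqref{eq:PDE}, where on $Q_x\times Q_y$ and on $Q_x$ respectively
\[
b=\frac{v_N\,u(x)u(y)(pJ-\Sigma)(x,y)}{\lambda|Q_x||Q_y|},\qquad \mu=\frac{v_N\,u(x)}{\xi^2|Q_x|},\qquad h=\frac{v_N\,u(x)f(x)}{\lambda|Q_x|}.
\]
On $Q_x\times Q_x$ the value of $b$ does not matter, and we set it equal to $\varphi(0)$. Each cell lies within distance $o(1)$ of its vertex, and $1-2\eps_0\le u\le1$. By \eqref{eq:cells} and \eqref{eq:inv}, condition \eqref{eq:contrast} therefore holds with $\eps=C_d\eps_0$ once $L$ is large, where $C_d$ depends only on $d$. We take $\eps_0$ small enough for Lemma~\ref{lem:ell} to apply.

\begin{prop}\label{prop:tau}
There is a choice of $K$ and $\eps_0$, depending only on $d$, such that for large $L$ every admissible $p$ satisfies
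\begin{equation}\label{eq:tauup}
\tau(x,y)\le KN^{-1}W_{\sqrt{\cmax}}\,(x-y)\qquad(x\ne y).
\end{equation}
If all $p<p_*$ are admissible, then $\tau_{p_*}(x,y)\gtrsim\Gt(x,y)$.
\end{prop}

\begin{proof}
If $\lambda\le1/2$, then $\cmax\le3$, and \eqref{eq:tauup} follows from $\tau\le\sum_n(pJ)^n$. Let $\lambda\ge1/2$ and take $f=pJ(\cdot,y)$. Then $0\le h\le2N^{-1}\one_{B(y,2)}$. Lemma~\ref{lem:ell}(ii), centred at $y$, gives
\[
(\tau pJ)(x,y)=u(x)F(x)\le C_dN^{-1}W_\xi(x-y).
\]
The constant does not depend on $K$, which only affects how large $L$ must be. Since $\tau\le I+\tau pJ$ and $\xi^2\le2\cmax$, this proves \eqref{eq:tauup} for a suitable $K$.

For the lower bound, note that $h\ge1/(2N)$ on $B(y,1/2)\setminus Q_y$. The Green function of the random walk with steps $\varphi$ is of order $|x|^{2-d}$ at infinity. Hence $\Res*h\ge c_dN^{-1}\br{\cdot-y}^{2-d}$ in the limit $\xi\to\infty$, that is, as $p\uparrow p_*$. For $\eps_0$ small, Lemma~\ref{lem:ell}(ii) shows that $\liminf_{p\uparrow p_*}\tau pJ\gtrsim\Gt$. The transpose of \eqref{eq:OZ} and the bound on $\Pi$ give $\tau\ge\tau pJ-CN^{-1}\Gt$ off the diagonal. The claim follows.
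\end{proof}

\section{Uniform Estimates}\label{sec:uniform}

The next lemma is the only place where $s>2$ is used. We write $\operatorname{osc}f=\sup f-\inf f$.

\begin{lemma}\label{lem:flat}
There is $\alpha>0$ such that for large $L$ the following holds. If $p'<p$ are admissible and $\cmax=2\cmax'\ge10$, then
\[
\operatorname{osc}\,\log(\chi'/\chi)\lesssim\cmax^{\,-\alpha}.
\]
\end{lemma}

\begin{proof}
Here $\lambda\ge1/2$. Let $r=\chi'/\chi$, so that $1/4\le r\le1$. By Lemma~\ref{lem:incr}, $1-r=\tau(f/\cmax)/u$ with $|f|\lesssim1$. Thus $1-r$ solves \eqref{eq:PDE} with $|h|\lesssim\xi^{-2}$, and Lemma~\ref{lem:ell}(i) gives
\begin{equation}\label{eq:holder}
|r(x)-r(y)|\lesssim(\br{x-y}/\xi)^{1/2}.
\end{equation}

Fix $x_0,x_1\in\Lambda$ and $R\ge1$. Apply Assumption H with radius $LR$ in the original units. We obtain $t$ with $|t-(x_1-x_0)|\le C_0R$, such that $S=\Lambda\,\triangle\,(\Lambda-t)$ has at most $CL^{-s}NR^{d-s}$ points in each ball of radius $R$.

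Let $x\in\Lambda\setminus S$. We compare percolation on $\Lambda$, and on $\Lambda-t$, with percolation on their intersection. A connection that is lost must pass through a vertex of $S$. The BK inequality and \eqref{eq:tauup} therefore give
\[
|\chi(x+t)-\chi(x)|\lesssim\cmax\,Y(x),\qquad Y(x):=N^{-1}\sum_{z\in S}W_\xi(x-z).
\]
The same bound holds for $\chi'$, because $\tau'\le\tau$. Hence $|r(x+t)-r(x)|\lesssim Y(x)$. Moreover,
\[
\sum_{x\in\Lambda\cap B(x_0,R)}Y(x)\lesssim\int W_\xi(y)\,\big|S\cap B(x_0-y,R+1)\big|\dd y\lesssim NR^{d-s}\xi^2.
\]
The ball $B(x_0,R)$ contains at least $cNR^d$ points of $\Lambda\setminus S$, so one of them has $Y(x)\lesssim R^{-s}\xi^2$. Use \eqref{eq:holder} to pass from $x_0$ to this point $x$, and from $x+t$ to $x_1$. This gives
\[
|r(x_1)-r(x_0)|\lesssim(R/\xi)^{1/2}+R^{-s}\xi^2.
\]
Take $R=\xi^{\vartheta}$ with $2/s<\vartheta<1$. Both terms are then negative powers of $\xi\asymp\cmax^{1/2}$.
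\end{proof}

We now run a forbidden-region argument of the kind used in \cite{HS90}.

\begin{prop}\label{prop:boot}
If $L$ is large, then every $p<p_*$ is admissible.
\end{prop}

\begin{proof}
Suppose that all of $[0,p]$ is admissible. We claim that at $p$
\begin{equation}\label{eq:better}
\lambda\le3/2,\qquad\tau\le I+K\Gt,\qquad\cmax\le(1+\eps_0)\cmin.
\end{equation}
The first bound follows from \eqref{eq:crude}, and the second from Proposition~\ref{prop:tau}.

For the third, fix $M\ge20$. If $\cmax_p\le M$, then \eqref{eq:crude} gives $\cmax_p/\cmin_p\le1+o(1)M$. Otherwise choose $p=p_0>p_1>\dots>p_n$ with $\cmax_{p_j}=2^{-j}\cmax_p$ and $M/2<\cmax_{p_n}\le M$. Lemma~\ref{lem:flat} gives
\[
\operatorname{osc}\log\chi_p\le\operatorname{osc}\log\chi_{p_n}+C\sum_{j<n}\cmax_{p_j}^{\,-\alpha}\le o(1)M+CM^{-\alpha}.
\]
Choosing first $M$ and then $L$ large proves \eqref{eq:better}.

It remains to exclude jumps. Fix $\hat p<p_*$, and suppose that \eqref{eq:better} holds at some $p'\le\hat p$. In the $n$-th term of \eqref{eq:series}, bound a longest step as in \eqref{eq:extract} and sum over the other steps. For $p'\le p\le\hat p$ with $(p-p')N\cmax_{\hat p}$ small, this gives
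\[
\tau\le\tau'+C(p-p')N\cmax_{\hat p}^{\,2}\,\Gt,\qquad 0\le\chi-\chi'\le C(p-p')N\cmax_{\hat p}^{\,2}.
\]
Thus \eqref{eq:better} at $p'$ implies admissibility on $[p',p'+\Delta]\cap[0,\hat p]$, where $\Delta>0$ depends only on $\hat p$ and $L$. Since \eqref{eq:better} holds at $0$, finitely many such steps cover $[0,\hat p]$.
\end{proof}

\section{Proof of Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:boot}, $\lambda_*:=p_*N$ lies in $[1/2,2]$. Lemma~\ref{lem:incr} gives $\cmax-\cmax'\asymp(\lambda-\lambda')\cmax^2$ for $p'$ close to $p$. Since $\cmax$ diverges at $p_*$, integration yields
\begin{equation}\label{eq:chi}
\chi_p(x)\asymp(\lambda_*-\lambda)^{-1}\qquad(x\in\Lambda,\ p<p_*).
\end{equation}

To see that $p_*=p_c$ we follow Duminil-Copin and Tassion \cite{DT16}. For a finite set $S\ni x$ let
\[
\phi_p(x,S)=p\sum_{u\in S,\,v\notin S}J(u,v)\,\Pp_p(x\leftrightarrow u\text{ in }S).
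\]
The BK inequality gives $\chi_p(x)\le|S|+\phi_p(x,S)\cmax_p$. Letting $p\uparrow p_*$ and using $\cmax\le2\cmin$, we get $\phi_{p_*}(x,S)\ge1/2$. Their differential inequality, whose proof is valid on any locally finite graph, states that for finite $B\ni x$
\[
\frac{\mathrm d}{\mathrm dp}\Pp_p(x\leftrightarrow B^c)\ge\frac1p\,\inf_{x\in S\subset B}\phi_p(x,S)\,\big(1-\Pp_p(x\leftrightarrow B^c)\big).
\]
Integrating it gives
\begin{equation}\label{eq:thetalow}
\theta_p(x)\ge1-(p_*/p)^{1/2}\qquad(p\ge p_*).
\end{equation}
Hence $p_c=p_*$, and \eqref{eq:gamma} follows. Since $\tau_p\uparrow\tau_{p_c}$ as $p\uparrow p_c$, Proposition~\ref{prop:tau} gives \eqref{eq:eta}.

For \eqref{eq:exp}, put $m_p(t)=\sup_x\sum_y\tau_p(x,y)e^{t|x-y|}$. Given $\vartheta,t_0\in(0,1)$, let $p_j=p_c(1-\vartheta^{2j})$ and $t_j=t_0\vartheta^j$, and write $\cmax_j=\cmax_{p_j}$. We show by induction that $m_{p_j}(t_j)\le6\cmax_j$, which is trivial for $j=0$.

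By \eqref{eq:tauup}, for $a\ge1$ the sum of $\tau_{p_j}(x,y)$ over $|x-y|>a\sqrt{\cmax_j}$ is at most $C\cmax_j/a$. Treat this region by H\"older's inequality. With \eqref{eq:chi} we obtain
\[
m_{p_j}(t_{j+1})\le e^{Cat_0}\cmax_j+(C\cmax_j/a)^{1-\vartheta}\,m_{p_j}(t_j)^{\vartheta}\le3\cmax_j,
\]
if $a$ is large in terms of $\vartheta$ and then $t_0$ is small. Now use \eqref{eq:series} with $p'=p_j$ and $p=p_{j+1}$. Here $qN\cmax_j\lesssim1-\vartheta$. If $\vartheta$ was chosen close enough to $1$, then
\[
m_{p_{j+1}}(t_{j+1})\le3\cmax_j\sum_{n\ge0}\big(C(1-\vartheta)\big)^n\le6\cmax_j.
\]
This advances the induction, and \eqref{eq:exp} follows by monotonicity in $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
The triangle bound follows from \eqref{eq:eta} and \eqref{eq:conv}. The upper bound on the second moment follows from \eqref{eq:exp}. For the lower bound, \eqref{eq:eta} shows that the vertices within distance $r$ of $x$ contribute at most $1+Cr^2$ to $\chi_p(x)$. So when $\chi_p(x)$ is large, at least half of it comes from distances of order $\sqrt{\chi_p(x)}$ or more. When $\chi_p(x)$ is bounded and $p\ge p_c/2$, the neighbours of $x$ give the bound.

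For the other two statements we use the entropy method of \cite{DM23,Hut22}. Explore $\C(x)$ one bond at a time, until it is exhausted or $n$ vertices have been found. Let $p<p_c\le p'\le2p_c$. Under $\Pp_p$ the expected number of bonds revealed is at most $2N\cmax_p$. By the chain rule, the relative entropy of the $p$-exploration with respect to the $p'$-exploration is at most $C(\lambda'-\lambda)^2\cmax_p$. Relative entropy dominates the squared Hellinger distance, so
\[
\Pp_{p'}(|\C(x)|\ge n)\le2\,\Pp_p(|\C(x)|\ge n)+C(\lambda'-\lambda)^2\cmax_p\lesssim\frac{n^{-1}+(\lambda'-\lambda)^2}{\lambda_*-\lambda}.
\]
Taking $p'=p_c$ and $p=p_c(1-n^{-1/2})$ gives $\Pp_{p_c}(|\C(x)|\ge n)\lesssim n^{-1/2}$, and in particular $\theta_{p_c}\equiv0$. Taking $p=2p_c-p'$ and $n\to\infty$ gives $\theta_{p'}(x)\lesssim(p'-p_c)/p_c$, which matches \eqref{eq:thetalow}.

Finally, let $p=p_c(1-c_1n^{-1/2})$. The upper bound just proved gives $\E_p[|\C(x)|;|\C(x)|\le n]\lesssim\sqrt n$, and this is at most $\chi_p(x)/2$ if $c_1$ is small. The tree-graph inequality gives $\E_p|\C(x)|^2\le\cmax_p^{\,3}$. By the Cauchy--Schwarz inequality,
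\[
\Pp_{p_c}(|\C(x)|>n)\ge\frac{\chi_p(x)^2}{4\cmax_p^{\,3}}\gtrsim n^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We return to the original units. Let $S$ contain each $x\in\Z^d\setminus\{0\}$ independently with probability $\frac12|x|^{-s}$, and put $\Lambda=\Z^d\setminus S$. The mean of $|S\cap B(x,R)|$ is at most $CR^d(R+|x|)^{-s}$. By Chernoff's bound,
\[
\Pp\big(|S\cap B(x,R)|\ge aR^{d-s}\big)\le\Big(\frac{CR^s}{a(R+|x|)^s}\Big)^{aR^{d-s}}.
\]
For large $a$, the sum of these bounds over $x\in\Z^d$ and integers $R\ge1$ is below $1/2$. So with positive probability $S$ has $O(R^{d-s})$ points in every ball of radius $R$. On this event $\Lambda$ satisfies Assumption H, with $t\in\Z^d$. It also contains arbitrarily large balls of $\Z^d$. Hence $\sup_x\chi_p(x)$ equals the susceptibility of $\Z^d$, which diverges at the critical probability $p_0$ of $\Z^d$.

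Let $a_r=\frac12(r+L)^{-s}$. Every vertex of $B(0,r+L)\setminus\{0\}$ is deleted with probability at least $a_r$. Explore the cluster of $0$, revealing $S$ along the way. Each attempt to reach a new vertex of this ball succeeds with conditional probability at most $(1-a_r)p_0$. This is Hammersley's comparison \cite{Ham80}. Theorem~\ref{thm:main} applies to $\Z^d$, so
\[
\E\big[\Pp^{\Lambda}_{p_0}(0\leftrightarrow B(0,r)^c)\big]\le\Pp^{\Z^d}_{(1-a_r)p_0}(0\leftrightarrow B(0,r)^c)\lesssim a_r^{-1}\exp(-cr\sqrt{a_r}/L).
\]
Since $s<2$, this is summable against $r^{d-1}$, and thus $\chi_{p_0}(0)<\infty$ almost surely. Only countably many graphs arise as $L$ varies, so a single $S$ works for all large $L$.
\end{proof}

\appendix

\section{Properties of Cut-and-Project Sets}\label{app:ex}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
For $R\ge1$ consider the lattice $\{(x/R,R^sx^*):(x,x^*)\in\mathbb L\}$. Its dual consists of the points $(Rk,R^{-s}k^*)$. By hypothesis the non-zero ones have length bounded below uniformly in $R$, as one sees by treating $|k^*|\le R^s$ and $|k^*|>R^s$ separately. The transference theorem \cite{Ban93} bounds the covering radius of a lattice by a dimensional constant divided by the length of the shortest non-zero dual vector. Hence every translate of
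\[
P_R=B(0,CR)\times B(0,CR^{-s})
\]
meets $\mathbb L$. Taking $R$ large shows that $\Lambda$ is relatively dense. It is uniformly separated because $\Omega$ is bounded.

Every ball of radius $CR$ thus contains some $t$ with $(t,t^*)\in\mathbb L$ and $|t^*|\le CR^{-s}$. The points of $\Lambda\,\triangle\,(\Lambda+t)$ come from lattice points whose second coordinate lies within $CR^{-s}$ of $\partial\Omega$. Since $P_R$ contains a fundamental domain, any set $X$ contains at most $C\operatorname{vol}(X+P_R)$ lattice points. This gives \eqref{eq:H}.

For $s<d/m$ the region $\{|k|\le\br{k^*}^{-1/s}\}$ has finite volume. By Siegel's mean value formula, almost every dual lattice has finitely many points in it, and no non-zero point with $k=0$. This gives the first example. In the second, the dual lattice is the embedding of a fractional ideal. The norms of its non-zero elements are bounded below, so $|k|^d|k^*|^m\ge c$.
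\end{proof}

\section{Proof of the Linear Operator Lemma}\label{app:op}

We follow the perturbation idea of Meyers \cite{Mey63}, using $L^{2d}$ norms on balls of varying size. All constants in this appendix depend only on $d$.

\paragraph{The reference operator.}
For $n\ge n_0(d)$ and $j\le3$, Fourier inversion after exponential tilting gives the standard bound $|\nabla^j\varphi^{*n}(x)|\lesssim n^{-(d+j)/2}e^{-c|x|^2/n}$. Write $\Res=\Gamma_0+\Gamma$, where $\Gamma_0$ collects the terms with $n<n_0$. Then $\Gamma_0$ is a measure of bounded mass and bounded support, and
\[
|\nabla^j\Gamma(x)|\lesssim E_j(x):=\br x^{2-d-j}e^{-c|x|/\xi}\qquad(j\le3).
\]
The Fourier transform of $\nabla^2\Gamma$ is bounded uniformly in $\xi$. By the Calder\'on--Zygmund theorem \cite[Chapter II]{Ste70}, convolution with $\nabla^2\Gamma$ is bounded on $L^{2d}$, again uniformly in $\xi$.

\paragraph{Weights and norms.}
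We treat both parts of the lemma together, with the choices
\[
\begin{array}{llll}
\text{(i)}&\rho=1+\xi,&W=1,&H=\xi^{-2};\\[2pt]
\text{(ii)}&\rho(x)=1+\tfrac1{100}\min(|x|,\xi),\quad&W=W_\xi,\quad&H(x)=\xi^{-2}W(x)+\br x^{-d-1}.
\end{array}
\]
In both cases $\rho$ is $\frac1{100}$-Lipschitz, $H\lesssim W/\rho^2$, and $\rho$, $W$, $H$ vary by bounded factors on $B(x,10\rho(x))$. Furthermore,
\begin{align}
E_j*H&\lesssim W/\rho^{j}&&(j=0,1),\label{eq:w1}\\
\int_{|y-x|>\rho(x)}E_j(x-y)\frac{W(y)}{\rho(y)}\dd y&\lesssim\frac{W(x)}{\rho(x)^{j-1}}&&(j=1,2),\label{eq:w2}\\
\int_{|y-x|>\rho(x)}\br{x-y}^{4-2d}\big(W(x)+W(y)\big)\dd y&\lesssim H(x).\label{eq:w3}
\end{align}
These are immediate in case (i). In case (ii) with $|x|\le\xi$, the first two are the usual bounds on convolutions of powers. For $|x|>\xi$, the weights are comparable to their values at $x$ in the region $|y-x|\le|x|/2$. Outside this region we use $E_j(x-y)\lesssim\xi^{2-d-j}(\xi/|x|)^{d+1}$, together with $\int H\lesssim1$ and $\int W/\rho\lesssim\xi$. The left side of \eqref{eq:w3} is at most $C\rho(x)^{4-d}W(x)+C\br x^{6-2d}$, where the second term comes from $|y|<|x|/2$. This is $O(H(x))$ because $d\ge7$.

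With $\nabla_zf(x)=f(x+z)-f(x)$, define
\[
\loc v=\sup_x\frac{\rho(x)}{W(x)}\Big(\rho(x)^{-d}\int_{B(x,\rho(x))}|v|^{2d}\Big)^{1/(2d)},\qquad\|f\|=\sup\frac{|f|}W+\sup_{|e|\le1}\loc{\nabla_ef}.
\]
For fixed $\xi$, the norm $\|f\|$ is equivalent to $\sup|f|/W$, and so it is complete. By \eqref{eq:w1},
\begin{equation}\label{eq:source}
\|\Res*h\|\lesssim\sup|h|/H.
\end{equation}
We also have
\begin{equation}\label{eq:CZ}
|\nabla\Gamma|*|v|\lesssim\loc v\,W,\qquad\loc{\nabla^2\Gamma*v}\lesssim\loc v.
\end{equation}
To prove this near a point $x$, split $v$ at the boundary of $B(x,5\rho(x))$. For the inner part, use H\"older's inequality in the first bound and boundedness on $L^{2d}$ in the second. For the outer part, $E_j(x-\cdot)$ varies by a bounded factor on each ball $B(y,\rho(y))$ with $y$ in the outer region. We may thus replace $|v|$ by $\loc v\,W/\rho$ and apply \eqref{eq:w2}.

\paragraph{The perturbation.}
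Equation \eqref{eq:PDE} is equivalent to $F=\Res*(h-\mathcal VF)$, where
\[
\mathcal Vf(x)=(\mu(x)-\xi^{-2})f(x)+\int\big(b(x,y)-\varphi(x-y)\big)\big(f(x)-f(y)\big)\dd y.
\]
We claim that
\begin{equation}\label{eq:contr}
\|\Res*\mathcal Vf\|\lesssim\eps\|f\|.
\end{equation}
Let $b_1(x,y)$ be the restriction of $b(x,y)-\varphi(x-y)$ to $|x-y|\le\rho(x)+\rho(y)$, and let $h_1$ be its contribution to $\mathcal Vf$. By \eqref{eq:contrast} and \eqref{eq:w3}, $|\mathcal Vf-h_1|\lesssim\eps\|f\|H$. This part is handled by \eqref{eq:source}.

Put $v_z(x)=b_1(x,x+z)\nabla_zf(x)$, which vanishes unless $|z|\le3\rho(x)$. Splitting $z$ into $\lceil|z|\rceil$ steps of length at most one gives
\[
\loc{v_z(\cdot-tz)}\lesssim k(z)\br z\,\|f\|\qquad(0\le t\le1).
\]
The symmetry of $b_1$ gives $v_{-z}(x)=-v_z(x-z)$. Therefore
\[
h_1=-\frac12\int\big(v_z-v_z(\cdot-z)\big)\dd z=-\operatorname{div}X,\qquad X:=\frac12\int\!\!\int_0^1z\,v_z(\cdot-tz)\dd t\dd z,
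\]
in the sense of distributions. Since $d>6$, we have $\int k(z)\br z^2\dd z\lesssim\eps$. Hence
\[
\sup|h_1|/W+\loc{h_1}+\loc X\lesssim\eps\|f\|.
\]
The first two terms control $\|\Gamma_0*h_1\|$. Next, $\Gamma*h_1=-\sum_i\partial_i\Gamma*X_i$, so \eqref{eq:CZ} gives $\|\Gamma*h_1\|\lesssim\loc X$. This proves \eqref{eq:contr}.

\paragraph{Conclusion.}
For small $\eps$, the map $f\mapsto\Res*(h-\mathcal Vf)$ is a contraction. Case (i) shows that \eqref{eq:PDE} has at most one bounded solution, so $F$ is the fixed point in both cases. By \eqref{eq:source} and \eqref{eq:contr}, $\|F\|\lesssim1$ and $\|F-\Res*h\|\lesssim\eps$. This proves part (ii).

For part (i), let $\bar F$ be the convolution of $F$ with a fixed smooth probability density supported in the unit ball. Both $\nabla\bar F$ and $F-\bar F$ are integrals of $\nabla_eF$ over $|e|\le1$ against bounded weights. Their $L^{2d}$ norms on any ball of radius $1+\xi$ are therefore $O(\xi^{-1/2})$. Morrey's inequality and the boundedness of $F$ give
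\[
|\bar F(x)-\bar F(y)|\lesssim(|x-y|/\xi)^{1/2},\qquad\int_{B(y,1)}|F-\bar F|\lesssim\xi^{-1/2}.
\]
Finally, \eqref{eq:PDE} can be written as
\[
\big(F(x)-\bar F(x)\big)\int b(x,y)\dd y=\int b(x,y)\big(F(y)-\bar F(x)\big)\dd y+h(x)-\mu(x)F(x).
\]
Here $\int b(x,y)\dd y\ge1/2$ and $|b(x,y)|\lesssim\br{x-y}^{4-2d}$. Hence $|F-\bar F|\lesssim\xi^{-1/2}$ everywhere, and part (i) follows.\hfill$\square$

\end{document}
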